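# Three-quadrant walks: the complete classification, and non-D-finiteness of the univariate series

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nonsingular weighted small-step model and every starting point, we determine whether the generating function of walks avoiding a quadrant is algebraic, D-finite or D-algebraic in all three variables. This proves a conjecture of Dreyfus and Trotignon, previously known in general only for the endpoint variables. It also proves the algebraicity conjectures for Gessel steps and for the Weyl models. For models with an infinite group, we then show that the point-to-point series and the length generating function are not D-finite, in three quadrants and in the quadrant, provided some step is horizontal or vertical.

## 1. Results

### Definitions

A *model* is a Laurent polynomial
$$S=\sum d_{ij}x^iy^j=H_-(x)/y+H_0(x)+H_+(x)y=V_-(y)/x+V_0(y)+V_+(y)x,$$
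with weights $d_{ij}\ge0$ indexed by $\{-1,0,1\}^2\setminus\{(0,0)\}$. We assume that it is *nonsingular*: its steps do not all lie in a closed half-plane bounded by a line through the origin. Put $K=1-tS$.

We use the cones $\mathcal C=\{i>0\text{ or }j>0\}$ and $\mathcal Q=\{i,j>0\}$. These are the usual cones translated by $(1,1)$, so the usual starting point is $(1,1)$. For $f=x^{i_0}y^{j_0}$, let
$$C_f=C(x,y;t)=\sum c_{ij}(t)x^iy^j$$
count weighted walks from $(i_0,j_0)$ whose vertices all lie in the chosen cone. Here $t$ marks the length. We extend $C_f$ linearly to Laurent polynomials $f$ supported in the cone.

In $\mathcal C$, the papers [BM21, BMW] also forbid the steps between $(1,0)$ and $(0,1)$. We write $\hat C_f$ for that variant.

The *group* $G$ is generated by the involutions
$$\iota_x(x,y)=\Big(x,\frac{H_-(x)}{H_+(x)y}\Big),\qquad \iota_y(x,y)=\Big(\frac{V_-(y)}{V_+(y)x},y\Big).$$
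If $G$ is finite, the *orbit sum* is $\mathcal O(f)=\sum_{g\in G}\operatorname{sgn}(g)\,f\circ g$. We say that $f$ *decouples* if $f=F_1(x,1/S)+F_2(y,1/S)$ for some bivariate rational functions $F_1,F_2$.

A series is *D-finite* (resp. *D-algebraic*) if it satisfies a nontrivial linear (resp. polynomial) differential equation over $\mathbb C(x,y,t)$ in each variable. We use the standard closure properties of these classes.

### Previous results

* Bousquet-Mélou [BM21] proved that the three-quadrant series is algebraic for the three Kreweras models. She solved one D-algebraic and two D-finite models by the same method.
* The simple, diagonal and king models are D-finite [BM16, BMW]. Thus 6 of the 23 unweighted finite-group models were settled in all variables.
* Mustapha [Mu] proved that the excursion series of the 51 unweighted infinite-group models is not D-finite.
* Dreyfus and Trotignon [DT] classified four of these 51 models. They conjectured that the three-quadrant series always has the same nature as the quadrant series.
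* The strongest general result is due to Elvey Price [EP], who classified $C$ for all weighted models **as a function of $x$ and $y$**.
* In the quadrant, the classification in all three variables is known [BMM, BBMR, DHRS, HS, DH, D, DEPR].

### New results

**Theorem A.** *Take any nonsingular weighted model and any starting point in $\mathcal C$, with monomial $f$. Then each of $C_f$ and $\hat C_f$ behaves as follows.*

1. *If $G$ is finite and $\mathcal O(f)=0$, it is algebraic over $\mathbb C(x,y,t)$.*
2. *If $G$ is finite and $\mathcal O(f)\ne0$, it is D-finite and not algebraic.*
3. *If $G$ is infinite and $f$ decouples, it is D-algebraic, but satisfies no linear differential equation in any one of $x,y,t$.*
4. *Otherwise, it satisfies no algebraic differential equation in any one of $x,y,t$.*

The proof applies to $\mathcal Q$ as well, with the same criteria. So the Dreyfus–Trotignon conjecture holds.

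By the lists in [BMM, BBMR], the 74 unweighted models started at $(1,1)$ fall into the four cases with counts 4, 19, 9 and 42. In particular, Gessel walks avoiding a quadrant have an algebraic generating function, as conjectured in [BM21, BMW].

The seven *Weyl models* of [BMW] are those for which $G$ acts on exponents as a finite reflection group with chamber $\mathcal Q$. The next statement is the algebraicity phenomenon conjectured in [BMW]. It was known for three of the seven models.

**Corollary.** *For a Weyl model, let $Q$ and $\hat C$ count walks in $\mathcal Q$ and in $\mathcal C$ from the same point of $\mathcal Q$. Let $g_0$ be the longest element of $G$. Then*
$$\hat C-\frac1{|G|-1}\sum_{g\ne g_0}\operatorname{sgn}(g)\,Q\circ g$$
*is algebraic over $\mathbb C(x,y,t)$.*

The second theorem concerns series in $t$ alone.

**Theorem B.** *Take a nonsingular weighted model with infinite group and at least one horizontal or vertical step. Take either cone $\mathcal C$ or $\mathcal Q$, and any starting point.*

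1. *For every endpoint $(i,j)$ in the cone, $c_{ij}(t)$ is not D-finite.*
2. *For all $x_0,y_0>0$, the series $C(x_0,y_0;t)$ is not D-finite. In particular, $C(1,1;t)$ is not.*

Part 1 was known for unweighted excursions [BRS, Mu]. Those proofs need an irrational critical exponent, which weighted models need not have.

Part 2 covers all 51 unweighted nonsingular infinite-group models. Together with the five singular models [MR, MM], it shows that, for all 79 quadrant models, $Q(1,1;t)$ is D-finite if and only if $G$ is finite. This was known in some cases, such as zero drift [BRS], and the question is also studied in [MPP]. I know of no earlier proof covering all models.

Theorem B makes no claim about purely diagonal step sets. It also makes no claim about $\hat C$ when $\hat C\neq C$.

### Sources of the method

Proposition 2 is essentially Elvey Price's functional equation [EP]. Describing solutions by their poles follows Kurkova and Raschel [KR12, KR15]. Section 5 adapts the strategy of [DEPR]. Identity (12) is a form of the Felder–Varchenko modular relation [FV]. Logarithmic terms at the critical point were found for one family of models in [EPNR].

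The main new arguments are a positivity lemma (Section 4), a short transfer from $t$ to $x$ (Lemma 8), and a monodromy computation (Section 7).

## 2. The kernel curve

The function $S(e^u,e^v)$ is strictly convex and proper. After rescaling $x,y,t$, which affects none of the statements, we may assume that its minimum is $S(1,1)=1$.

For $0<t<1$, the closure $E_t$ of $\{K=0\}$ in $\mathbb P^1\times\mathbb P^1$ is a smooth curve of genus one [DR; EP, §2]. We uniformize it as $(X(z),Y(z))$, $z\in\mathbb C/\Lambda$, using
$$dz=\pm\frac{dx}{xy\,\partial_yS}.$$
We write $f(z)$ for $f(X(z),Y(z))$.

The zeros and poles of $X$ and $Y$ are the *base points*. Their coordinates $(x,y)$ do not depend on $t$. Since $dz$ is defined over $\mathbb C(t)$, the Laurent coefficients of $X$ and $Y$ at a base point lie in $\mathbb C(t)$.

Let $\Gamma=E_t\cap\mathbb R_{>0}^2$. In logarithmic coordinates it is a strictly convex oval around the origin. Orient it clockwise for $\mathcal C$ and counterclockwise for $\mathcal Q$. Choose the sign of $dz$ so that $z$ increases along $\Gamma$, and put $\tau=\oint_\Gamma dz>0$.

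For $|x|=1$, Rouché's theorem shows that $yK$ has one root with $|y|<1$ and one, possibly infinite, with $|y|>1$. The same holds with $x$ and $y$ exchanged. So $\{|X|=1\}\cup\{|Y|=1\}$ consists of four disjoint circles.

The oval crosses each circle once, transversally. Hence the circles are non-contractible and cut $E_t$ into four annuli, one for each sign pattern of $(\log|X|,\log|Y|)$. Let $\omega$ be the period along these circles, with $\operatorname{Im}\omega>0$. Then $\Lambda=\mathbb Z\omega+\mathbb Z\tau$.

On the cylinder $\mathbb C/\mathbb Z\omega$, the components of $\{|X|\gtrless1\}$ and $\{|Y|\gtrless1\}$ form a chain of overlapping strips. Choose consecutive strips $\Sigma_0,\dots,\Sigma_M$, from left to right, as follows.

* For $\mathcal C$, take $M=3$ and strips on which $|X|>1$, $|Y|<1$, $|X|<1$, $|Y|>1$.
* For $\mathcal Q$, take $M=1$ and strips on which $|X|<1$, $|Y|<1$.

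Put $\Omega_k=\Sigma_{k-1}\cap\Sigma_k$.

The oval lifts to a horizontal line. On this line, let $m_0\in\Sigma_0$ be the point where $X$ is extremal, and $m_M\in\Sigma_M$ the point where $Y$ is extremal. The outer normal to the oval always makes an acute angle with the position vector. It therefore turns by $M\pi/2<2\pi$ between $m_0$ and $m_M$. So $\rho=2(m_M-m_0)$ satisfies
$$0<\rho<2\tau. \tag{1}$$

Choose the origin so that $m_0=\omega/2$. Then $\iota_x$ lifts to $z\mapsto-z$, which preserves $\Sigma_0$. Likewise $\iota_y$ lifts to $z\mapsto\rho-z$, which preserves $\Sigma_M$. The numbers $\omega,\tau,\rho$ and the lifts of the base points are analytic in $t$ near $(0,1)$.

**Lemma 1.** *If $G$ is finite, $\rho/\tau$ is a rational constant. If $G$ is infinite, $\rho/\tau$ is not constant.*

*Proof.* The map $\iota_y\iota_x$ acts as translation by $\rho$. So $G$ is finite exactly when $\rho/\tau$ is a rational constant. It remains to show that a constant ratio $\rho/\tau=c$ must be rational.

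By the coarea formula, $\tau$ is the derivative with respect to $1/t$ of the area of $\{S(e^u,e^v)\le1/t\}$. This area has exact order $\log^2t$ as $t\to0$, so $\tau$ is not meromorphic at $0$. Periods have regular singularities, so $\tau$ is not single-valued near $0$.

A loop around $0$ therefore changes $\tau$ by a nonzero $\delta\in\Lambda$. It changes $\rho$ by an element of $\Lambda$, because $\iota_y\iota_x$ is defined over $\mathbb C(t)$. Hence $c\delta\in\Lambda$. As $c$ is real, it is rational. ∎

## 3. An explicit solution

Recording where walks first leave the cone gives
$$KC=f-B(x)-A(y). \tag{2}$$
For $\mathcal C$, the series $B$ and $A$ are power series in $1/x$ and $1/y$. For $\mathcal Q$, they are power series in $x$ and $y$. We put the constant term in $B$. For $0<t<1$, all these series have absolutely summable coefficients.

**Proposition 2.** *For $0<t<1$ there is an even meromorphic function $b$ on the cylinder such that $b=B(X)$ on $\Sigma_0$, $f-b=A(Y)$ on $\Sigma_M$, and*
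$$b(z)-b(z-\rho)=f(z)-f(\rho-z). \tag{3}$$

*Proof.* Put $g_0=B$ and $g_M=-A$. For $\mathcal Q$, put $C_1=C$ and $f_1=f$.

For $\mathcal C$, write $C=C_1+C_2+C_3$ and $f=f_1+f_2+f_3$ according to the regions $\{i\le0<j\}$, $\{i,j>0\}$ and $\{j\le0<i\}$. Put
$$g_1=B-f_1+KC_1,\qquad g_2=f_3-A-KC_3.$$
In both cases, (2) gives
$$KC_k=f_k+g_k-g_{k-1}\qquad(1\le k\le M). \tag{4}$$

In the three-quadrant case, $KC_1$ agrees with $KC$ in the columns $i\le-1$. Hence
$$g_1=\gamma(y)-t\,xV_+(y)\,c(y),\qquad c(y)=\sum_{j\ge1}c_{0j}y^j, \tag{5}$$
where $\gamma$ is a power series. On $E_t$, the function $W=XYV_+(Y)$ satisfies
$$tW^2+Y(tV_0-1)W+tY^2V_+V_-=0.$$
So $W$ is finite wherever $Y$ is, and $g_1$ is holomorphic on $\Sigma_1$. Symmetrically, $g_2$ is holomorphic on $\Sigma_2$.

Thus each $g_k$ is holomorphic on $\Sigma_k$. On $\Omega_k$, the function $f_k$ is holomorphic and $C_k$ converges, so (4) gives $g_{k-1}=g_k+f_k$ there. The formulas
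$$b=g_k+f_1+\dots+f_k\quad\text{on }\Sigma_k \tag{6}$$
therefore define a meromorphic function on $\Sigma=\bigcup_k\Sigma_k$.

This function is even on $\Sigma_0$, so it extends evenly to $\Sigma\cup(-\Sigma)$. The end strips of that region are $\Sigma_M$ and $-\Sigma_M=\Sigma_M-\rho$. Since $A(Y)$ is invariant under $z\mapsto\rho-z$, equation (3) holds on $\Sigma_M$. It then extends $b$ to the whole cylinder. ∎

If $X(z_1)=x$ and $Y(z_2)=y$, with $z_1\in\Sigma_0$ and $z_2\in\Sigma_M$, then (2) becomes
$$KC=f(x,y)-f(z_2)+b(z_2)-b(z_1). \tag{7}$$
This identity persists under analytic continuation.

**Lemma 3.** *For each $(i,j)$ in the cone there is a functional $L_{ij}$ such that $c_{ij}-L_{ij}(b)\in\mathbb C(t)$. It is a finite $\mathbb C(t)$-linear combination of Laurent coefficients at lifts of base points. It kills constants and does not depend on $f$.*

*Proof.* The coefficients of $B$ and $A$ are recovered, by triangular systems over $\mathbb C(t)$, from the Taylor expansions of $g_0$ and $g_M$ at base points.

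For $g_1$ in the three-quadrant case, let $p$ and $p'=\iota_yp$ be the zeros of $Y$ in $\Sigma_1$. At $p+v$ and $p'-v$, the values of $Y$ agree and those of $X$ differ. So (5) gives an invertible $2\times2$ system over $\mathbb C(t)((v))$ for $\gamma(Y)$ and $c(Y)$. This recovers the coefficients of $g_1$, and $g_2$ is treated symmetrically.

Each $C_k$ is a power series in two variables. Comparing homogeneous components in (4) successively expresses each $c_{ij}$ through finitely many of these coefficients and those of $f$. Now use (6).

Finally, $A(Y)$ vanishes at a base point in $\Sigma_M$, so the constant Laurent coefficient of $b$ there lies in $\mathbb C(t)$. Subtracting a multiple of this coefficient makes the functional kill constants. ∎

We now solve (3). Put $\ell(v)=v/(1-v)$ and $e_\alpha(z)=e^{2\pi iz/\alpha}$. When $\operatorname{Im}(\beta/\alpha)>0$ and $\operatorname{Im}(\gamma/\alpha)>0$, define
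$$\Psi(z|\alpha;\beta,\gamma)=\frac{2\pi i}\alpha\sum_{m,n\ge0}\Big[\ell\big(e_\alpha(m\beta+n\gamma-z)\big)+\ell\big(e_\alpha((m+1)\beta+(n+1)\gamma+z)\big)\Big].$$
Up to normalization, this is the logarithmic derivative of the elliptic gamma function. It is meromorphic in all its arguments and $\alpha$-periodic in $z$.

Set $\varepsilon(m)=\frac12$ for $m\ge0$ and $\varepsilon(m)=-\frac12$ for $m<0$. The poles of $\Psi$ are simple. Each triple $(l,m,n)\in\mathbb Z^3$ contributes residue $\varepsilon(m)+\varepsilon(n)$ at $l\alpha+m\beta+n\gamma$.

Telescoping gives $\Psi(z)-\Psi(z-\beta)=Z(z|\alpha;\gamma)$, where
$$Z(z|\alpha;\gamma)=\frac{2\pi i}\alpha\sum_{n\ge0}\Big[\ell\big(e_\alpha(n\gamma-z)\big)-\ell\big(e_\alpha((n+1)\gamma+z)\big)\Big].$$
Also $Z(z)-Z(z-\gamma)=-2\pi i/\alpha$. So $Z$ differs by an affine function from the Weierstrass function $\zeta(z;\alpha,\gamma)$.

For a finite sum $\mu$ of principal parts, write
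$$(\mu*h)(z)=\sum_p\operatorname{Res}_{v=p}\mu(v)h(z-v),$$
where $p$ runs over the poles of $\mu$. This is a finite combination of translates of $h$ and its derivatives.

**Proposition 4.** *There is a finite sum $\mu$ of principal parts such that*
$$b=\mu*\Psi(\,\cdot\,|-\omega;\tau,\rho)+\mathrm{const}(t). \tag{8}$$
*Its poles have the form $p$ or $\rho+\tau-p$, with $p$ a lift of a base point, and its coefficients lie in $\mathbb C(t)$. Its residues sum to zero, and $\mu(\rho+\tau-z)=-\mu(z)$.*

*Proof.* Write $[h]$ for the formal sum of the principal parts of $h$ on the cylinder. Let $T,R,J_0,J_1$ denote substitution of $z-\tau$, $z-\rho$, $-z$, $\rho-z$ for $z$. Then $R=J_1J_0$.

Let $F^+$ (resp. $F^-$) be the sum over $k$ of the principal parts of $f_k$ to the right (resp. left) of $\Omega_k$. Then $[f]=F^++F^-$. By (6), $[b]=F^+$ on $\Sigma$. Put
$$N=\sum_{n\ge0}R^n(F^+-J_1F^-).$$
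We claim that $[b]=N+J_0N$.

The sum $F^+$ is supported to the right of $\Sigma_0$, and $F^-$ to the left of $\Sigma_M$. Hence $N-F^+$ is supported to the right of $\Sigma_M$, and $J_0N$ to the left of $\Sigma_0$. So the claim holds on $\Sigma$.

Both sides are $J_0$-invariant. Moreover, $[f]-[b]$ and
$$[f]-N-J_0N=(1+J_1)(F^--J_0N)$$
are both $J_1$-invariant. The difference of the two sides is thus invariant under $J_0$ and $J_1$. The images of $\Sigma$ under the group they generate cover the cylinder, which proves the claim.

Next, $\nu=(1-T)F^+=-(1-T)F^-$ consists of the principal parts of each $f_k$ between $\Omega_k$ and $\Omega_k+\tau$. It is finite, its residues sum to zero, and it depends analytically on $t$. Lift it to $\mathbb C$ and put $\mu=\nu-TJ_1\nu$. On the cylinder, $\mu=(1-T)(F^+-J_1F^-)$ and $J_0\mu=-T^{-1}R^{-1}\mu$. Therefore
$$[b]=\sum_{m,n\in\mathbb Z}\big(\varepsilon(m)+\varepsilon(n)\big)\,T^mR^n\mu. \tag{9}$$

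So $b-\mu*\Psi$ is entire and $\omega$-periodic. By (3), $(1-T)(1-R)b=0$, so $(1-T)(1-R)$ maps $b-\mu*\Psi$ to a constant. This operator multiplies each nonconstant Fourier mode by a nonzero number. Hence $b-\mu*\Psi$ is constant. ∎

The constant in (8) is fixed by the last step of Lemma 3. In particular, $b$ is jointly meromorphic in $(z,t)$.

## 4. The second convention, and positivity

Cutting a walk at its first forbidden step gives
$$\hat C_f=C_f-h_1C_x-h_2C_y,\qquad h_1=td_{1,-1}\hat c_{01},\quad h_2=td_{-1,1}\hat c_{10}. \tag{10}$$
Here $C_x$ and $C_y$ count walks from $(1,0)$ and $(0,1)$. For fixed $t$, Section 3 therefore applies to $\hat C_f$, with $f-h_1x-h_2y$ in place of $f$.

Put $U(z)=b(z)-b(z-\tau)$. By (3), it has periods $\omega$ and $\rho$.

**Lemma 5.** *Let $f$ be a monomial and $0<t<1$. In either convention, the function $v\mapsto U(\frac{\omega+\tau}2+v)$ is odd, is bounded and nonnegative on $(0,\rho/2)$, and is not identically zero. Consequently, $U$ is nonconstant and*
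$$\int_{\omega/2}^{\omega/2+\rho}U(z)\,e^{2\pi iz/\rho}\,dz\ne0.$$

*Proof.* Oddness follows from the evenness of $v\mapsto b(\omega/2+v)$.

Let $z=\omega/2+v$ with $v$ real, and let $(x,y)=(X(z),Y(z))\in\Gamma$. The numbers $td_{ij}x^iy^j$ define a random walk. Let $\sigma(v)$ be the probability that it never leaves the cone and, in the second convention, never takes a forbidden step. Then
$$f(x,y)\,\sigma(v)=f(x,y)-h_1x-h_2y-B(x)-A(y),$$
with $h_1=h_2=0$ in the first convention. In particular, $B$ and $A$, which have nonnegative coefficients, converge on all of $\Gamma$.

The extrema of $X$ on $\Gamma$ are at $v=0$ and $v=\pm\tau/2$. So $X$ stays in the open disc of convergence of $B$ for $|v|<\tau/2$. By the identity theorem, $B(X)=b$ there. Similarly, the identity for $A(Y)$ in Proposition 2 holds for $|v-\rho/2|<\tau/2$. Using (1), we obtain
$$f\sigma=0\ \text{ for }\ \tfrac{\rho-\tau}2<v<\tfrac\tau2,\qquad f\sigma=b(z)-b(z-\tau)\ \text{ for }\ \tfrac\tau2<v<\tfrac{\tau+\rho}2.$$
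These two arcs cover $\Gamma$ except for two points. It remains to show that $\sigma>0$ on some open arc.

The drift of the random walk is an outer normal to the oval. So both its coordinates are positive on an open arc. By the law of large numbers, it suffices that the walk can reach points arbitrarily deep inside $\mathcal Q$, or, for $\mathcal C$, deep inside $\{i>0\}$ or $\{j>0\}$.

For $\mathcal C$, repeat a step that increases a positive coordinate. For $\mathcal Q$, nonsingularity provides one of the steps $(1,0),(0,1),(1,1)$. Repeat it, and then repeat a step that increases the other coordinate.

Finally, the integral is a nonzero multiple of $\int_0^{\rho/2}U(\frac{\omega+\tau}2+v)\sin(2\pi v/\rho)\,dv>0$. ∎

## 5. Theorem A: the positive statements

We work near a generic $t_0\in(0,1)$. Call $p(t)$ an *algebraic point* if $X(p)$ and $Y(p)$ are algebraic over $\mathbb C(t)$ or infinite. These points form a group containing $\Lambda$, $\rho$ and the base points. By (9), the poles of $b$ are algebraic points, with polar coefficients in $\mathbb C(t)$.

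We use three classical facts about elliptic functions.

* **(E1) Isogenies.** If $\Lambda'\subset\Lambda$ has finite index, its invariants are algebraic in $t$. The function $\wp(z;\Lambda')$ is algebraic over $\mathbb C(X(z),t)$ and over $\mathbb C(Y(z),t)$. Its finite values at algebraic points are algebraic.
* **(E2) Picard–Fuchs equations.** If $\wp(z;\Lambda)$ is an algebraic function of $t$ and other variables, then the span of $1,z,\zeta(z;\Lambda)$ over the algebraic functions is stable under differentiation. So $z$ and $\zeta(z;\Lambda)$ are D-finite. So are the periods and quasi-periods.
* **(E3)** The function $\zeta(z;\alpha,\beta)$ is D-algebraic in its three arguments (compare [BBMR, §6]).

Recall also that an elliptic function is a constant plus the combination of the functions $\zeta^{(j)}(z-p)$ prescribed by its principal parts.

**Proposition 6.** *Let $f$ be a Laurent polynomial supported in the cone. Then $C_f$ and all the $c_{ij}$ are:*

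* *(a) algebraic, if $G$ is finite and $\mathcal O(f)=0$;*
* *(b) D-finite, if $G$ is finite;*
* *(c) D-algebraic, if $f$ decouples.*

*Proof.* By (7) and Lemma 3, we may ignore an additive function of $t$ in $b$. It suffices to prove the required property for $b(z_1(x,t))$, for $b(z_2(y,t))$, and for the Laurent coefficients of $b$ at base points.

Suppose $|G|=2n$, so that $n\rho=n'\tau$ for some integer $n'$. Put $\Lambda'=\mathbb Z\omega+\mathbb Zn'\tau$. Summing (3) gives
$$b(z)-b(z-n'\tau)=\mathcal O(f)(z). \tag{11}$$

(a) Here $b$ is $\Lambda'$-elliptic, with algebraic poles and polar coefficients. Its residues sum to zero. So in its decomposition for $\Lambda'$ we may, up to a constant, replace each $\zeta(z-p)$ with $p\notin\Lambda'$ by
$$\zeta(z-p)-\zeta(z)+\zeta(p)=\frac12\,\frac{\wp'(z)+\wp'(p)}{\wp(z)-\wp(p)},$$
and drop the term $\zeta(z)$. By (E1), all terms are now algebraic, and so are their Laurent coefficients at algebraic points.

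(b) Let $\eta$ be the quasi-period of $\zeta(z;\Lambda)$ along $\omega$, and put
$$\varphi(z)=\frac{\omega\,\zeta(z;\Lambda)-\eta z}{2\pi i}.$$
This function is $\omega$-periodic, and $\varphi(z+\tau)=\varphi(z)+1$ by Legendre's relation. By (11), $b-\mathcal O(f)\varphi/n'$ is $\Lambda'$-elliptic.

Its poles are algebraic points, and by (E2) its polar coefficients are D-finite in $t$. As in (a), it is a constant plus a combination of algebraic functions with D-finite coefficients. By (E2), $\varphi(z_1)$, $\varphi(z_2)$ and the Laurent coefficients of $\varphi$ at algebraic points are D-finite too.

(c) If $f=F_1(X,t)+F_2(Y,t)$, then $b-F_1(X,t)$ is invariant under both $z\mapsto-z$ and $z\mapsto\rho-z$. So it has periods $\omega$ and $\rho$. Its poles and polar coefficients are algebraic. It is therefore a constant plus a combination of functions $\zeta^{(j)}(z-p;\omega,\rho)$ with algebraic coefficients. Now use (E2), (E3) and closure under composition. ∎

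**Lemma 7.** *The difference $\hat C_f-C_f$ is D-algebraic. It is algebraic if $G$ is finite.*

*Proof.* The monomials $x$ and $y$ decouple. When $G$ is finite they have orbit sum zero, since each is fixed by an element of sign $-1$. So $C_x$, $C_y$ and their coefficients have the stated property.

Apply this also to the reversed model $S(1/x,1/y)$, whose group is conjugate to $G$. By time reversal, the coefficients $c_{10}$ and $c_{01}$ of $C_f$ have the property as well.

Extracting the coefficients of $x$ and $y$ in (10) gives a linear system for $h_1,h_2$. Its matrix is $I+O(t)$, and all its entries have the property. Hence so do $h_1$ and $h_2$. ∎

*Proof of the Corollary.* The alternating sum of (2) over $G$, for the quadrant, gives $\sum_g\operatorname{sgn}(g)\,Q\circ g=\mathcal O(f)/K$. This series has no terms on the two axes, and $Q\circ g_0$ is its part outside $\mathcal C$.

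Its restriction to $\mathcal C$ therefore satisfies the recurrence for walks in $\mathcal C$. That is,
$$\sum_{g\ne g_0}\operatorname{sgn}(g)\,Q\circ g=C_h,\qquad h=\sum_{g\ne g_0}\operatorname{sgn}(g)\,f\circ g.$$
Since $\mathcal O(h)=(|G|-1)\,\mathcal O(f)$, Proposition 6(a) applies to $f-h/(|G|-1)$. Lemma 7 finishes the proof. ∎

## 6. Theorem A: the negative statements

An equation for $C$ in the variable $x$ gives, by (2), an equation of the same type for $B$, for all but finitely many fixed $t$. The variable $y$ is symmetric. For $C$, the conclusions of the next three arguments are those of [EP]. We include proofs in order to cover $\hat C$ and all starting points.

**Non-algebraicity.** Suppose $G$ is finite and $\mathcal O(f)\ne0$. By (11), $B$ has infinitely many branches for generic $t$. So $C$ is not algebraic, and by Lemma 7 neither is $\hat C$.

**No linear equation in $x$.** Suppose $G$ is infinite. By Lemma 1, we may fix a generic $t$ with $\rho/\tau$ irrational.

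If $B$ satisfied a linear equation, the poles of $b$ would lie above finitely many values of $x$. The poles of $U$ would then lie in finitely many classes modulo $\Lambda$. Since $U$ is $\rho$-periodic, it would have no poles and be constant. This contradicts Lemma 5, in either convention.

**No algebraic differential equation in $x$.** We use the following criterion [DHRS, §3].

> Let $\rho$ have infinite order modulo $\Lambda$. Let $b$ be meromorphic, with $h=b(z)-b(z-\rho)$ a $\Lambda$-elliptic function. If $b$ is differentially algebraic, then $Dh=g(z)-g(z-\rho)$ for some nonzero $D\in\mathbb C[\partial_z]$ and some $\Lambda$-elliptic $g$.

Suppose $G$ is infinite and $C$ satisfies an algebraic differential equation in $x$. Let $k_0$ be the field generated by the weights. Fix a generic $t$, transcendental over $k_0$, with $\rho/\tau$ irrational. Apply the criterion to $h=(1-J_1)f$.

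Consider an orbit of translation by $\rho$ in $\mathbb C/\Lambda$. Translate the principal parts of $h$ along it to one point and add them. The sum is zero, because $D$ acts injectively on principal parts. So a suitable combination $g$ of translates of $\zeta$ and its derivatives satisfies $(1-R)g=h+c$, with $c$ constant.

As $J_1h=-h$, we also have $(1-R)J_0g=h-c$. Thus $\tilde g=(g+J_0g)/2$ is even and elliptic, and $(1-J_1)\tilde g=(1-R)\tilde g=h$. Therefore $\tilde g\in\mathbb C(X)$ and $f-\tilde g\in\mathbb C(Y)$.

By the Nullstellensatz, such a decomposition of $f$ exists over a finite extension of $k_0(t)$. Taking traces gives one over $k_0(t)$. Since $t$ is transcendental, $f$ decouples. By Lemma 7, the same conclusion holds if we start from $\hat C$.

The next lemma completes the proof of Theorem A.

**Lemma 8.** *If $C$ satisfies a linear (resp. algebraic) differential equation in $t$, then it satisfies one in $x$. The same holds for $\hat C$.*

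*Proof.* For $\hat C$, first absorb $h_1x$ into $B$ and $b$, and $h_2y$ into $A$.

By (2), $B(x)+A(y)$ satisfies an equation of the given type in $t$. Specialize $y$ to a generic constant $y_1$. Then $B(x)+A(y_1)$ satisfies such an equation, and so does $A(y)-A(y_1)$. After moving $A(y_1)$ from $A$ to $B$ and $b$, we may assume that $B$ and $A$ each satisfy one.

Now use $(x,y)=(X,Y)$ as local coordinates on $(z,t)$-space, so that $t=1/S(x,y)$. Differentiation in $t$ at fixed $x$ is a rational multiple of $\partial_y$. So the equation for $B$ becomes an equation for $b$ in $\partial_y$, over $\mathbb C(x,y)$. Likewise, the equation for $A$ becomes an equation for $f-b$ in $\partial_x$. Both equations hold everywhere, by analytic continuation.

Thus $b$ is D-finite (resp. D-algebraic) as a function of $(x,y)$. This property survives the algebraic change of variables to $(x,t)$. So $B$, and hence $C$, satisfies an equation of the given type in $x$. ∎

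## 7. Proof of Theorem B

Assume the hypotheses of Theorem B. We continue (8) around $t=1$ and show that the branches of each series cannot span a finite-dimensional space.

### 7.1 The curve near $t=1$

The curve $E_1$ has a node at $(1,1)$, with two complex conjugate branches.

Suppose these branches lay on different components. The components would be conjugate and of bidegree $(1,1)$. Then $xy(S-1)$ would be nonnegative on $\mathbb R^2$, so $S(-1,-1)\ge1$. This is impossible when there is a horizontal or vertical step.

So the node lies on a single component. Being singular, that component has bidegree $(2,2)$. Hence $E_1$ is irreducible and has no other singular point. The total space of the family is smooth at the node, since $\partial_tK\ne0$ there.

We use the standard description of such a fibre, of type $I_1$ [Ko]. Over a small disc around $t=1$, the family with the node removed is $\{s\in\mathbb C^*\}/q(t)^{\mathbb Z}$, where $q$ has a simple zero at $1$. Any chosen section can be taken as $s=1$. Holomorphic sections through smooth points are given by nonvanishing holomorphic functions $s(t)$.

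In these coordinates, $\iota_x$ is $s\mapsto s_1/s$, with $s_1$ holomorphic and nonvanishing. Its fixed points are $\pm\sqrt{s_1}$ and $\pm\sqrt{s_1q}$. The oval shrinks to the node, so it is homotopic to $\{|s|=1\}$ and contains the last two fixed points. Our origin is therefore one of $\pm\sqrt{s_1}$, which is a holomorphic section. We may thus take
$$s=e^{2\pi iz/\tau},\qquad q=e^{2\pi i\omega/\tau}.$$

This has three consequences.

* The period $\tau$ is single-valued near $1$, and one positive turn sends $\omega$ to $\omega+\tau$.
* After adding multiples of $\omega$, each lift $p$ of a base point has $p/\tau$ holomorphic at $1$. We use these lifts in $\mu$ and $L_{ij}$, which are then single-valued.
* The ratio $\rho/\tau$ is holomorphic and positive at $1$.

To see the last point, write $\iota_y$ as $s\mapsto s_2/s$, with $s_2$ holomorphic and nonvanishing. Then $s_2$ equals $e^{2\pi i\rho/\tau}$ up to a power of $q$. That power is trivial, because $\rho/\tau$ is real for real $t<1$. If $\rho/\tau$ vanished at $1$, the nontrivial involution $s\mapsto1/s$ of $E_1$ would fix both $x$ and $y$, which is absurd.

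### 7.2 The branches of $b$

Put
$$e(z)=e^{2\pi iz/\rho},\qquad\lambda=e(\tau),\qquad w=e(\omega),\qquad u=\frac{2\pi i}\rho\sum_p\operatorname{Res}_{v=p}\mu(v)e(v).$$
By the antisymmetry of $\mu$, replacing $e(v)$ by $\lambda e(-v)$ does not change $u$.

**Lemma 9.** *For every starting point, $u$ is not identically zero.*

*Proof.* The residues of $\mu$ sum to zero, so $U$ differs by a constant from $\mu*Z(\cdot|\rho;\omega)$. For real $t$ close to $1$, the ratios $p/\rho$ stay bounded while $w\to0$. We may therefore expand every term $\ell$ as a geometric series on the line $-\omega/2+\mathbb R$.

The coefficient of $e(-z)$ in this expansion is $u/(1-w)$. It is nonzero by Lemma 5 and the $\omega$-periodicity of $U$. ∎

By Lemma 1, there is an open sector $V$ with vertex $1$ on which $\operatorname{Im}(\tau/\rho)>0$. On $V$, the function $\lambda$ is nonconstant and $|\lambda|<1$.

On any sector of bounded argument,
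$$\operatorname{Im}\frac\omega\rho=\operatorname{Im}\Big(\frac\tau\rho\cdot\frac{\log q}{2\pi i}\Big)\longrightarrow+\infty\qquad(t\to1).$$
Fix a determination of $\omega$ on $V$, and shrink $V$ so that $\operatorname{Im}(\omega/\rho)>0$ on it. The same inequality then holds on $V$ for $\omega_k=\omega+2k\tau$, for every $k\ge0$.

So (8) can be continued by approaching $1$, making $2k$ turns, and coming back out through $V$. Up to additive constants, the resulting branches are
$$b_k=\mu*\Psi(\cdot|-\omega_k;\tau,\rho).$$
They all satisfy (3), with the same right-hand side.

For $t\in V$, we can also define $\psi_k=\mu*\Psi(\cdot|\rho;\tau,\omega_k)$.

**Lemma 10.** *Fix $t\in V$. There is a meromorphic function $g$, with $g(z)-g(z-\tau)$ constant, such that*
$$b_k=g+\psi_k+\mathrm{const}_k\qquad(k\ge0). \tag{12}$$
*There is also a meromorphic function $\psi_\infty$ such that, locally uniformly in $z$ as $k\to\infty$,*
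$$\psi_k(z)=\psi_\infty(z)+\frac{uw}{1-\lambda}\big(e(z)+e(-z)\big)\lambda^{2k}+O(\lambda^{4k}), \tag{13}$$
$$\psi_k(z-k\tau)=\frac u{1-\lambda}\big(e(-z)+w\,e(z)\big)\lambda^k+O(\lambda^{2k}). \tag{14}$$

*Proof.* The principal parts of $b_k-\psi_k$ are the translates of $\mu$ by $l\omega_k+m\tau+n\rho$, with weights
$$\big(\varepsilon(m)+\varepsilon(n)\big)-\big(\varepsilon(m)+\varepsilon(l)\big)=\varepsilon(n)-\varepsilon(l).$$
These weights do not depend on $m$. Reindexing $m$ shows that the principal parts do not depend on $k$.

Next,
$$(1-T)(b_k-\psi_k)=\mu*\big(Z(\cdot|-\omega_k;\rho)-Z(\cdot|\rho;\omega_k)\big).$$
This is constant, because the bracket is affine and the residues of $\mu$ sum to zero.

Put $g=b_0-\psi_0$. Then $b_k-\psi_k-g$ is entire, and its $\tau$-difference is constant. It is $\rho$-periodic by (3). Since $|\lambda|<1$, its nonconstant Fourier coefficients vanish. This proves (12).

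For (13) and (14), note that $e(\omega_k)=w\lambda^{2k}$, and use $\ell(v)=v+O(v^2)$ in the series for $\Psi$. In (13), the function $\psi_\infty$ collects the terms $\ell(e(m\tau-z))$, which do not depend on $k$. The two expressions for $u$ give the stated coefficients. ∎

From now on, *generic* means outside a countable subset of $V$.

**Lemma 11.** *Let $\Phi_k$ be the branch on $V$, after $2k$ turns, of a function $\Phi(t)$. Suppose that for some integer $d\ge1$ and for generic $t$,*
$$\Phi_k=a+a'k+\delta\lambda^{dk}+O(\lambda^{(d+1)k}),\qquad\delta\ne0.$$
*Then $\Phi$ is not D-finite.*

*Proof.* Suppose it is. A double turn around $1$ acts linearly on the solution space of its differential equation. Let $\Pi$ be the characteristic polynomial of this map, which does not depend on $t$. Let $\mathsf E$ be the shift $k\mapsto k+1$. Then $\Pi(\mathsf E)\Phi_k=0$ for $t$ near $1$.

Apply $(\mathsf E-1)^2\Pi(\mathsf E)$ to the expansion, divide by $\lambda^{dk}$, and let $k\to\infty$. This gives $\Pi(\lambda^d)=0$ for generic $t$ near $1$. That is impossible, because $\lambda$ is not constant. ∎

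### 7.3 Fixed endpoints

Let $P$ be the starting point and $P'$ the endpoint, and write $u_P$ for $u$. Put $\chi(z)=e(z)+e(-z)$. By Lemma 3, (12) and (13), the branches of the series counting walks from $P$ to $P'$ have the form
$$a+u_P\,v_{P'}\,\lambda^{2k}+O(\lambda^{4k}),\qquad v_{P'}=\frac{w\,L_{P'}(\chi)}{1-\lambda}.$$
The factor $v_{P'}$ does not depend on $P$. By Lemma 9, all the $u_P$ are nonzero for generic $t$.

*Some $v_{P'}$ is nonzero.* Consider a base point in $\Sigma_0$ where $X=\infty$ (for $\mathcal C$) or $X=0$ (for $\mathcal Q$). Each positive-order Taylor coefficient of $b=B(X)$ there is a finite $\mathbb C(t)$-combination of the $c_{ij}$. If all the $v_{P'}$ vanished, then by (13) so would every positive-order Taylor coefficient of $\chi$ at that point. But $\chi$ is not constant.

*Every $v_{P'}$ is nonzero.* Mark the data of the reversed model with a star. The map $(x,y)\mapsto(1/x,1/y)$ identifies the two ovals. It sends each extremal point to the opposite one, at distance $\tau/2$. So both models have the same $\rho/\tau$, and hence the same $\lambda$. Time reversal now gives
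$$u_P\,v_{P'}=u^*_{P'}\,v^*_P\qquad\text{for all }P,P'.$$
Choosing $P'$ with $v_{P'}\ne0$ shows that every $v_P^*$ is nonzero. Every $u^*_{P'}$ is nonzero by Lemma 9. Hence every $v_{P'}$ is nonzero.

Lemma 11, with $d=2$, proves part 1 of Theorem B.

### 7.4 The series $C(x_0,y_0;t)$

Let $P_1$ be a point of $E_t$ with $X=x_0$, and $P_2$ a point with $Y=y_0$. The rational functions $S(x_0,\cdot)$ and $S(\cdot,y_0)$ have degree two. So each $P_i$ has degree exactly two over $\mathbb C(t)$. Their conjugates are $\iota_xP_1$ and $\iota_yP_2$.

For small $t$, continue (7) to $(x_0,y_0)$. It shows that $C(x_0,y_0;t)$ is D-finite if and only if
$$\Phi(t)=b(z_2)-b(z_1)$$
is, where $z_i(t)$ is a suitable lift of $P_i$.

Continue $\Phi$ along $(0,1)$, with small detours around finitely many points, and then into $V$. All poles of the functions in (8), (12) and (13) lie above the $G$-orbits of the base points. These orbits consist of $\mathbb C(t)$-rational points, so $z_1$ and $z_2$ avoid the poles for generic $t$.

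**Monodromy of $z_i$.** A double turn around $1$ fixes $P_i$. It also fixes a determination of $s(P_i)$. This is clear if $P_i$ tends to a smooth point of $E_1$. If $P_i$ tends to the node, take the unique determination with $|q|<|s|<1$.

So a double turn adds $\kappa_i\tau$ to $z_i$, for some integer $\kappa_i$. Adding $\omega$ to $z_i$ does not change $b(z_i)$, and it adds $2$ to $\kappa_i$. We may therefore assume $\kappa_i\in\{0,-1\}$.

**The expansion.** By (12),
$$\Phi_k=a+a'k+\psi_k(z_2+\kappa_2k\tau)-\psi_k(z_1+\kappa_1k\tau).$$
By (13) and (14), this has the form required in Lemma 11, with $d=2$ if $\kappa_1=\kappa_2=0$ and $d=1$ otherwise. As $u\ne0$, the coefficient $\delta$ can vanish only in the following cases.

* If $\kappa_1=\kappa_2=0$: when $\chi(z_1)=\chi(z_2)$, that is, $z_1\in\pm z_2+\mathbb Z\rho$.
* If $\kappa_1=\kappa_2=-1$: when $z_1\in z_2+\mathbb Z\rho$ or $z_1\in-z_2-\omega+\mathbb Z\rho$.
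* If $\kappa_i=-1$ for exactly one $i$: when $w\,e(2z_i)=-1$, that is, $2z_i+\omega\in(\mathbb Z+\frac12)\rho$.

Put $\Delta_1=2z_1$ and $\Delta_2=2z_2-\rho$. Each of the three cases gives a relation
$$n_1\Delta_1+n_2\Delta_2\equiv n\rho\pmod\Lambda,\qquad n_1,n_2\in\mathbb Z,\quad n\text{ odd}. \tag{15}$$

**Excluding (15).** Suppose one such relation held for uncountably many $t$. It would then hold on the generic curve, over the algebraic closure of $\mathbb C(t)$. There $\Delta_1$ and $\Delta_2$ are the divisor classes of $P_1-\iota_xP_1$ and $P_2-\iota_yP_2$, while $\rho$ is a class defined over $\mathbb C(t)$.

A group is never the union of two proper subgroups. So some Galois automorphism over $\mathbb C(t)$ moves both $P_1$ and $P_2$. It negates the left side of (15) and fixes the right side. Hence $2n\rho\in\Lambda$ with $n\ne0$, and $G$ is finite. This is a contradiction.

There are only countably many relations (15), so $\delta\ne0$ for generic $t$. Lemma 11 proves part 2 of Theorem B. ∎
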